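\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Rc}{\mathcal{R}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Assumption}{A}

\begin{document}

\title{Time dependent mean-field games\\ with couplings of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study second-order time dependent mean-field games with an increasing local coupling. For Hamiltonians of quadratic or superquadratic growth in dimension $d\geq 3$, classical solutions were known only when the coupling grows at most like a power of order $1/d$. The one exception was the purely quadratic Hamiltonian, to which the Hopf--Cole transformation applies. We remove every growth restriction on the coupling, in every dimension, under an explicit pinching condition on the Hessian of the Hamiltonian at infinity. The condition holds for quadratic growth with ellipticity ratio below $d/(d-2)$. It also holds for the model superquadratic and subquadratic Hamiltonians of growth $\gamma$ when $|\gamma-2|\leq 1/(10(d+1))$. The proof gives a bound on the density that is independent of the behavior of the coupling at large densities. It rests on an $L^n$ version, with $n>d$, of the second-order estimate of Lasry and Lions, which we derive from a Bellman function of Burkholder type.
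\end{abstract}

\section{Introduction}

Mean-field games were introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC} to describe equilibria in large populations of small agents. If each agent pays for the density at its own position, the equilibrium solves
\begin{equation}\label{mfg}
\begin{cases}
-u_t+H(x,Du)=\Delta u+g(m)\\
m_t-\div(D_pH(x,Du)\,m)=\Delta m
\end{cases}
\end{equation}
in $Q=\Tt^d\times[0,T]$, together with
\begin{equation}\label{data}
u(\cdot,T)=u_T,\qquad m(\cdot,0)=m_0 .
\end{equation}
We take $d\geq2$ throughout. The model problem is
\begin{equation}\label{model}
H(x,p)=a_0(x)(1+|p|^2)^{\gamma/2}+V(x),\qquad g(m)=m^\alpha,
\end{equation}
where $a_0>0$ and $V$ are smooth, $\alpha>0$, and $\gamma=2+\mu>1$.

An increasing $g$ drives agents away from crowded regions, so one expects a large exponent $\alpha$ to be harmless. This is the case for weak solutions \cite{Por,CGPT}. For classical solutions with $d\geq3$ and arbitrary $T$, it has been confirmed in two situations. The first is $\gamma<\frac{d+2}{d+1}$, where the energy estimate already controls the drift (see \cite{Gof}). The second is the purely quadratic Hamiltonian, which Cardaliaguet, Lasry, Lions and Porretta \cite{CLLP} treated with the Hopf--Cole transformation.

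The other known results restrict $\alpha$. Gomes, Pimentel and S\'anchez-Morgado studied subquadratic Hamiltonians in \cite{GPSsub}. In \cite{GPS}, which is the starting point of this paper, they obtained the first smooth solutions for superquadratic Hamiltonians, assuming
\[
0<\mu<1,\qquad \alpha<\frac{2}{d(1+\mu)-2}.
\]
They also pointed out that the argument of \cite{CLLP} appears not to carry over even to Hamiltonians that are quadratic only at infinity. Later progress came from maximal regularity for Hamilton--Jacobi equations, due to Cirant and Goffi \cite{CG} and Cirant \cite{Cir}; see \cite{KZ} for the endpoint case. According to the recent survey in \cite{Gof}, the best ranges obtained in this way are, with $\gamma'=\gamma/(\gamma-1)$,
\[
\alpha<\frac{d\gamma'}{(d-2)(d+2-\gamma')}\quad(\gamma\leq2),
\qquad
\alpha<\frac{\gamma'\,[(d+2)(\gamma-1)-2]}{(d+2-\gamma')\,[d(\gamma-1)-2]}\quad(\gamma>2).
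\]
Both bounds tend to $2/(d-2)$ as $\gamma\to2$, although no bound is needed for $H=|p|^2$. It was conjectured in \cite{CG} that the restriction on $\alpha$ can be dropped. The question is listed as open in \cite{Gof}, including for quadratic growth.

We prove the conjecture, in every dimension and for all increasing couplings, for an explicit class of Hamiltonians.

\begin{teo}\label{main}
Suppose that Assumptions A\ref{aH}--A\ref{adata} of Section \ref{sec:ass} hold. Then, for every $T>0$, problem \eqref{mfg}--\eqref{data} has a unique solution $(u,m)\in C^\infty(Q)\times C^\infty(Q)$, and $m>0$.
\end{teo}

The coupling is only required to be smooth, non-negative and non-decreasing. It may be $m^\alpha$ for any $\alpha>0$, or $e^m$, and it may be constant on intervals. No smallness is required of the data. The following Hamiltonians are covered.

\begin{Corollary}\label{cor}
Let $g\in C^\infty((0,\infty))$ be non-negative and non-decreasing. Let $u_T$ be smooth, and let $m_0$ be a smooth positive probability density. Then \eqref{mfg}--\eqref{data} has a unique smooth solution in each of the following cases.
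\begin{enumerate}
\item $H$ is the model Hamiltonian in \eqref{model} and $|\gamma-2|\leq\dfrac{1}{10(d+1)}$.
\item $H=\frac12A(x)p\cdot p+b_0(x)\cdot p+V(x)$ has smooth coefficients, $A(x)$ is symmetric and positive definite, and $(d-2)\lambda_{\max}(A(x))<d\,\lambda_{\min}(A(x))$ for every $x$.
\end{enumerate}
\end{Corollary}

We do not settle the conjecture for all $\gamma$. Our interval of exponents shrinks like $1/d$, and we do not know whether this is necessary. The constant $10$ has not been optimized.

The works quoted above estimate $g(m)$ in a Lebesgue space and then treat it as a source in the Hamilton--Jacobi equation. The restriction on $\alpha$ comes from that step. We use instead the sign of $g'$. To see how, let $H=|p|^2/2$. Then $-Du$ is the drift of the optimal diffusion, and $Du+2D\log m$ is the drift of its time reversal. The computation in Section \ref{sec:second} shows that
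\[
t\longmapsto\int_{\Tt^d}m\,\bigl(|Du|^n-|Du+2D\log m|^n\bigr)\,dx
\]
is non-decreasing for every $n\geq2$ and every non-decreasing $g$. If $n>d$, the dissipation of such a quantity controls the drift well enough to bound $m$. For other Hamiltonians this particular integrand no longer works. We replace it by a function that is convex along directions determined by the eigenvalues of $D^2_{pp}H$.

Functions of this kind were found by Burkholder in his work on martingale transforms \cite{Bur,Bur2}. We use his function, and a second one patterned on the Bellman function of Nazarov and Treil \cite{NT}. Evaluating a Bellman function along linear heat flows is an established method in harmonic analysis \cite{PV,VN,CD}. To our knowledge it has not been applied to mean-field games. Here the function must also give the coupling a sign, and it must accommodate a Hessian $D^2_{pp}H$ that is unbounded or degenerate at infinity.

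\section{Assumptions and outline of the proof}\label{sec:ass}

We write $\jp p=(1+|p|^2)^{1/2}$ and $\mu_\pm=\max(\pm\mu,0)$. Unless otherwise indicated, single integrals are over $\Tt^d$ and double integrals are over $Q$.

\subsection{Assumptions}

The first three hypotheses concern the Hamiltonian, which has growth $2+\mu$.

\begin{Assumption}\label{aH}
$H\in C^\infty(\Tt^d\times\Rr^d)$, the matrix $D^2_{pp}H$ is everywhere positive definite, and $|D^2_{xp}H|\leq C\jp p^{1+\mu}$.
\end{Assumption}

\begin{Assumption}\label{apinch}
There are a positive function $a\in C^\infty(\Tt^d)$ and constants $\kappa\in[0,1)$ and $R\geq0$ such that
\[
(1-\kappa)\,a(x)\jp p^{\mu}I\leq D^2_{pp}H(x,p)\leq(1+\kappa)\,a(x)\jp p^{\mu}I
\qquad\text{for }|p|\geq R .
\]
\end{Assumption}

\begin{Assumption}\label{arange}
One of the following holds:
\[
\text{\rm(a)}\ \ \mu=0\ \text{ and }\ \kappa<\frac1{d-1};
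\qquad\qquad
\text{\rm(b)}\ \ \max(|\mu|,\kappa)\leq\frac1{10(d+1)}.
\]
\end{Assumption}

Neither the oscillation of $a$ nor the ellipticity ratio of $D^2_{pp}H$ in $\{|p|<R\}$ is restricted. The remaining hypotheses concern the coupling and the data.

\begin{Assumption}\label{ag}
$g\in C^\infty((0,\infty))$ is non-negative and non-decreasing.
\end{Assumption}

\begin{Assumption}\label{adata}
$u_T,m_0\in C^\infty(\Tt^d)$, $m_0>0$ and $\int m_0=1$.
\end{Assumption}

For the Hamiltonian in \eqref{model},
\[
D^2_{pp}H=(2+\mu)\,a_0\jp p^\mu\bigl(I+\mu\jp p^{-2}p\otimes p\bigr),
\]
so A\ref{apinch} holds with $\kappa=|\mu|/(2+\mu)$. The condition $\kappa<1/(d-1)$ is equivalent to $(d-2)(1+\kappa)<d(1-\kappa)$. In the second case of Corollary \ref{cor} we can therefore take for $a$ a smooth approximation of $(\lambda_{\max}+\lambda_{\min})/2$. Hence the Corollary follows from Theorem \ref{main}.

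By A\ref{aH} and A\ref{apinch}, we have $c\jp p^\mu I\leq D^2_{pp}H\leq C\jp p^\mu I$ for all $p$. Integration along rays gives
\begin{equation}\label{growth}
\begin{gathered}
H\geq-C,\qquad |H|+|D_xH|\leq C\jp p^{2+\mu},\qquad |D_pH|\leq C\jp p^{1+\mu},\\
p\cdot D_pH-H\geq c\jp p^{2+\mu}-C .
\end{gathered}
\end{equation}

\subsection{Outline of the proof}

We first fix three exponents. In case (a), choose $n\in(d,d+1]$ with $(n-1)\kappa<1$, and let $s=2+(n+d)/2$. In case (b), let $n=d+1$ and $s=n+3/2$. In both cases set $q=n/(1+\mu)$. Then $q\geq n-1/10$, and
\begin{equation}\label{exps}
\begin{gathered}
q>2,\qquad n\geq2+\mu,\qquad s>(d+2)(1+\mu),\\
n+1+\mu\leq s<\min(n,q)+2 .
\end{gathered}
\end{equation}
For $(p,z)\in\Rr^d\times\Rr^d$ let
\[
N=N(p,z)=\jp p+|z|^{1/(1+\mu)} .
\]
We call $\lambda$ \emph{admissible at $p$} if $a(x)\lambda$ is an eigenvalue of $D^2_{pp}H(x,p)$ for some $x$. We denote by $D^2\Phi[\xi,\eta]$ the second derivative of $\Phi$ in the direction $(\xi,\eta)$.

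We say that $\Phi\in C^1$ is \emph{piecewise $C^2$} if its domain is the union of two relatively closed sets $\Omega^\pm$, and there are $C^2$ functions $\Phi^\pm$ on the whole domain such that $\Phi=\Phi^\pm$ and $D\Phi=D\Phi^\pm$ on $\Omega^\pm$. Statements about second derivatives then refer to $\Phi^\pm$ on $\Omega^\pm$. In this situation $D\Phi$ is locally Lipschitz. The chain rule for its composition with a smooth map holds almost everywhere, because two Lipschitz functions have the same derivatives almost everywhere on the set where they coincide.

The algebraic part of the proof is the following statement.

\begin{Proposition}[Bellman function]\label{bellman}
Suppose that A\ref{aH}--A\ref{arange} hold. There are a piecewise $C^2$ function $\Phi:\Rr^d\times\Rr^d\to\Rr$ with $\Phi(p,0)=0$, and constants $c,C>0$, such that:
\begin{enumerate}
\item[\rm(B1)] $|\Phi_p|\leq CN^{n-1}$, $|\Phi_z|\leq CN^{n-1-\mu}$, $|\Phi_{pz}|\leq CN^{n-2-\mu}$ and $|\Phi_{zz}|\leq CN^{n-2-2\mu}$;
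\item[\rm(B2)] $\Phi_p\cdot z\leq0$;
\item[\rm(B3)] $-\Phi_{zz}\geq cN^{n-2-2\mu}I$;
\item[\rm(B4)] for every $\xi\in\Rr^d$ and every $\lambda$ admissible at $p$,
\[
D^2\Phi[\xi,-\lambda\xi]\geq c\bigl(N^{n-2}+\lambda^2N^{n-2-2\mu}\bigr)|\xi|^2 .
\]
\end{enumerate}
\end{Proposition}

We turn to the a priori estimates. Fix any $M>\max m_0$ and set
\[
I_0=\bigl[\tfrac12\min m_0,\,M\bigr].
\]
A constant is called \emph{universal} if it depends only on $d$, $H$, $T$, $u_T$, $m_0$, $M$, the exponents, and an upper bound for $\|g\|_{C^1(I_0)}$. In particular, it does not depend on the values of $g$ above $M$.

Let $(u,m)$ be a smooth solution of \eqref{mfg}--\eqref{data}. By the maximum principle $m>0$, and $\int m=1$ at all times. We set
\[
p=Du,\qquad y=D\log m,\qquad z=\frac{2y}{a(x)},\qquad b=D_pH(x,Du),
\]
and, with $N=N(p,z)$,
\[
\Ee=N^{n-2}|Dp|^2+N^{n-2-2\mu}|Dy|^2,\qquad \Dd=\iint m\,\Ee .
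\]
Differentiating $\int m\,\Phi(p,z)$ in time leads to the next result. The choice $\Phi=-p\cdot z$ would give the usual second-order estimate, which is the one used in \cite{GPS,CG}.

\begin{teo}\label{second}
Suppose that A\ref{aH}--A\ref{adata} hold, and let $(u,m)$ be a smooth solution of \eqref{mfg}--\eqref{data}. Then, with $C$ universal,
\[
\Dd\leq C+C\iint m\,\jp{Du}^{n+1+\mu}.
\]
\end{teo}

The right-hand side is of lower order. It can be absorbed with the help of moment bounds for $u$, and this gives the main estimate.

\begin{teo}\label{apriori}
Suppose that A\ref{aH}--A\ref{adata} hold, and let $\sigma=s/(1+\mu)>d+2$. There are $\theta\in(0,1)$, depending only on $d$ and $\sigma$, and a universal constant $C_*$ such that every smooth solution of \eqref{mfg}--\eqref{data} satisfies
\[
\iint m\,|D_pH(x,Du)|^\sigma+\|m\|_{C^{\theta,\theta/2}(Q)}\leq C_* .
\]
\end{teo}

The last ingredient is the solvability of the problem when the coupling is bounded.

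\begin{Lemma}\label{bounded}
Suppose that A\ref{aH}--A\ref{adata} hold and that $g$ is bounded. Then \eqref{mfg}--\eqref{data} has a smooth solution.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C_*$ be the constant of Theorem \ref{apriori} for $g$. Choose a smooth, bounded, non-decreasing function $\psi$ with $\psi(m)=m$ for $m\leq\max(M,C_*)$. By Lemma \ref{bounded}, the problem with coupling $g\circ\psi$ has a smooth solution $(u,m)$. Since $g\circ\psi=g$ on $I_0$, Theorem \ref{apriori} applies to it with the same constant, and $0<m\leq C_*$. Therefore $(u,m)$ solves the original problem.

Uniqueness follows from the argument of \cite{LL}. Test the difference of the first equations for two solutions with $m_1-m_2$, and the difference of the second equations with $u_1-u_2$. The monotonicity of $g$, the strict convexity of $H$ and the positivity of the densities give $Du_1=Du_2$. Then $m_1=m_2$, and finally $u_1=u_2$.
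\end{proof}

Section \ref{sec:elem} contains two elementary estimates. Proposition \ref{bellman} is proved in Section \ref{sec:bell}, Theorem \ref{second} in Section \ref{sec:second}, Theorem \ref{apriori} in Section \ref{sec:fp}, and Lemma \ref{bounded} in Section \ref{sec:hj}. In Sections \ref{sec:elem}, \ref{sec:second} and \ref{sec:fp}, we assume A\ref{aH}--A\ref{adata}, $(u,m)$ is a smooth solution, and constants are universal.

\section{Preliminary estimates}\label{sec:elem}

Since $g\geq0$, the comparison principle gives $u\geq\min u_T-T\max|H(\cdot,0)|$. We can thus fix a universal $C_0$ such that $v=u+C_0\geq1$.

\begin{Lemma}[Moments of the value function]\label{moments}
For every $r\geq2$ there is a constant $C$, depending also on $r$, such that
\[
\iint m\,v^r+\iint v^{r-1}g(m)\leq C+CJ_r,
\qquad\text{where } J_r=\iint m\,\jp p^{2+(r-2)\mu_-}.
\]
\end{Lemma}

\begin{proof}
Multiply the first equation in \eqref{mfg} by $rv^{r-1}$ and use $H\geq-C$. For every $t$ we obtain
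\begin{equation}\label{mom1}
\int v^r(t)\leq C+r\iint v^{r-1}g+C\iint v^{r-1}.
\end{equation}
The two equations together give
\[
\frac{d}{dt}\int mv^r=-r\int mv^{r-1}(p\cdot D_pH-H+g)+r(r-1)\int mv^{r-2}|p|^2 .
\]
Let $c$ be the constant in \eqref{growth}. Considering separately the cases $cv\geq(r-1)\jp p^{\mu_-}$ and $cv<(r-1)\jp p^{\mu_-}$, we find
\[
(r-1)v^{r-2}|p|^2\leq c\,v^{r-1}\jp p^{2+\mu}+C\jp p^{2+(r-2)\mu_-}.
\]
Hence, with $M_0=\max m_0$,
\begin{equation}\label{mom2}
\int mv^r(t)+r\int_0^t\!\!\int mv^{r-1}g\leq M_0\int v^r(0)+C\iint mv^{r-1}+CJ_r .
\end{equation}
Insert \eqref{mom1} with $t=0$ into \eqref{mom2} with $t=T$. By A\ref{ag},
\[
M_0\,g(m)\leq\frac{M_0}{M}\,m\,g(m)+M_0\,g(M),
\]
and $M_0/M<1$. So the term containing $g$ on the right is absorbed, and
\[
\iint(1+m)v^{r-1}g\leq C+CJ_r+C\iint(1+m)v^{r-1}.
\]
By \eqref{mom1} and \eqref{mom2}, the same bound holds for $\iint(1+m)v^r$. Young's inequality then removes the last integral.
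\end{proof}

\begin{Lemma}\label{fisher}
$\displaystyle\iint m|y|^{q+2}\leq C\Dd$.
\end{Lemma}

\begin{proof}
Since $my=Dm$,
\[
\int m|y|^{q+2}=-\int m\div(|y|^qy)\leq C\int m|y|^q|Dy| .
\]
The Cauchy--Schwarz inequality yields $\int m|y|^{q+2}\leq C\int m|y|^{q-2}|Dy|^2$. Finally, $|y|^{q-2}\leq CN^{n-2-2\mu}$ because $q>2$.
\end{proof}

\section{Construction of the Bellman function}\label{sec:bell}

We build a homogeneous function on $E\times E$, where $E=\Rr^{d+1}$, and then restrict it to an affine subspace. The extra coordinate turns $|p|$ into $\jp p$ and keeps us away from the singularities at the origin.

\subsection{Two homogeneous functions}

For $p,\zeta\in E\setminus\{0\}$ set
\[
X=|p|,\qquad Y=|\zeta|,\qquad \rho=X/Y,\qquad G=\frac{X+(n-1)Y}{n}.
\]
In the region $Y\leq X$ let $U=W=(X^n-Y^n)/n$. In the region $X\leq Y$ let
\[
U=(X-Y)\,G^{n-1},\qquad W=\tfrac23\,Y^n\bigl(\rho^{3/2}-1\bigr).
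\]
The function $U$ is Burkholder's \cite{Bur,Bur2}.

For $B=U$ or $B=W$, write $B_p=\Theta p$ and $B_\zeta=-\Lambda\zeta$. If $Y\leq X$, then $\Theta=X^{n-2}$ and $\Lambda=Y^{n-2}$. If $X\leq Y$, then
\begin{equation}\label{TL}
\begin{aligned}
\Theta_U&=G^{n-2},&\Lambda_U&=G^{n-2}\bigl(n-1-(n-2)\rho\bigr),\\
\Theta_W&=Y^{n-2}\rho^{-1/2},\qquad&\Lambda_W&=\tfrac23Y^{n-2}\bigl(n-(n-\tfrac32)\rho^{3/2}\bigr).
\end{aligned}
\end{equation}
These expressions agree on $\{X=Y\}$, where $U=W=0$. Thus $U$ and $W$ are piecewise $C^2$, and they are homogeneous of degree $n$.

\begin{Lemma}\label{UW}
For $B=U$ and $B=W$, the derivatives $B_p$, $B_\zeta$, $B_{p\zeta}$ and $B_{\zeta\zeta}$ are bounded on bounded sets, and
\begin{equation}\label{struct}
\Lambda\geq cY^{n-2},\qquad -B_{\zeta\zeta}\geq\Lambda I,\qquad
(B_p+B_\zeta)\cdot(\zeta-p)\leq-\tfrac12\Lambda|\zeta-p|^2 .
\end{equation}
If $Y\leq X$, then
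\begin{equation}\label{hout}
D^2B[\xi,\omega]\geq X^{n-2}|\xi|^2-(n-1)Y^{n-2}|\omega|^2 .
\end{equation}
If $X\leq Y$, then
\begin{align}
D^2U[\xi,\omega]&\geq G^{n-2}\bigl(|\xi|^2-(n-1)^2|\omega|^2\bigr),\label{hU}\\
D^2W[\xi,\omega]&\geq Y^{n-2}\bigl(\tfrac12\rho^{-1/2}|\xi|^2-2n\rho^{1/2}|\xi||\omega|-\tfrac23n^2|\omega|^2\bigr).\label{hW}
\end{align}
\end{Lemma}

\begin{proof}
The bounds on the derivatives, the lower bound on $\Lambda$, and \eqref{hout} are read off from the formulas. In every case $\Lambda$ is non-decreasing in $Y$. This gives $-B_{\zeta\zeta}=\Lambda I+Y^{-1}\partial_Y\Lambda\,\zeta\otimes\zeta\geq\Lambda I$.

For the last inequality in \eqref{struct}, note that
\[
(\Lambda\zeta-\Theta p)\cdot(\zeta-p)=\frac{\Lambda+\Theta}{2}|\zeta-p|^2+\frac{\Lambda-\Theta}{2}(Y^2-X^2).
\]
The last term is non-negative when $Y\leq X$, and also for $U$ when $X\leq Y$. It remains to consider $W$ when $X\leq Y$. We may take $Y=1$, so that $\Lambda\geq1$. If $\varphi$ is the angle between $p$ and $\zeta$, then
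\begin{align*}
(\Lambda\zeta-\Theta p)\cdot(\zeta-p)&=(\Lambda-\rho^{1/2})(1-\rho)+(1-\cos\varphi)(\Lambda\rho+\rho^{1/2})\\
&\geq\tfrac12\Lambda(1-\rho)^2+\Lambda\rho(1-\cos\varphi)=\tfrac12\Lambda|\zeta-p|^2 .
\end{align*}

Now let $X\leq Y$, $\xi_1=\xi\cdot p/X$ and $\omega_1=\omega\cdot\zeta/Y$. Differentiating \eqref{TL} gives
\begin{align*}
D^2U[\xi,\omega]={}&G^{n-2}\bigl(|\xi|^2-(n-1)^2\omega_1^2\bigr)-\Lambda_U\bigl(|\omega|^2-\omega_1^2\bigr)\\
&+\frac{n-2}{n}\,XG^{n-3}\bigl(\xi_1+(n-1)\omega_1\bigr)^2 .
\end{align*}
Since $\Lambda_U\leq(n-1)G^{n-2}$, this proves \eqref{hU}. For $W$, at $Y=1$, we have $W_{pp}\geq\frac12\rho^{-1/2}I$, $W_{XY}=(n-\frac32)\rho^{1/2}$, $\Lambda_W\leq\frac23n$, and
\[
-W_{YY}=\tfrac23\bigl(n(n-1)-(n-\tfrac32)(n-\tfrac52)\rho^{3/2}\bigr)\leq\tfrac23n^2 .
\]
These imply \eqref{hW}.
\end{proof}

\subsection{A change of variables}

In case (a) let $B=U+\epsilon_0W$, where $\epsilon_0>0$ is chosen in Section \ref{sec:conv}. In case (b) let $B=W$. In both cases $B_\zeta=-\Lambda\zeta$ and \eqref{struct} holds.

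We relate $\zeta$ to a new variable $z\in E$ by
\begin{equation}\label{change}
z=\ell^\mu w,\qquad\text{where}\quad w=\zeta-p,\quad \ell^2=Y^2+\frac{X^2}{n^2}.
\end{equation}
When $\mu=0$ this reads $\zeta=p+z$, and all the error terms below vanish. When $\mu\neq0$ we have $n\geq3$ and $|\mu|\leq1/(10n)$. Since $Y|w|\leq Y^2+XY\leq(1+n/2)\ell^2$,
\begin{equation}\label{small}
|\mu|\,Y|w|\leq\ell^2/12 .
\end{equation}
Hence $\partial z/\partial\zeta=\ell^\mu(I+\mu\ell^{-2}w\otimes\zeta)$ is invertible. For fixed $p\neq0$ the map $\zeta\mapsto z$ is smooth and proper, so it is a diffeomorphism of $E$ by Hadamard's theorem. Its inverse $\zeta(p,z)$ is smooth in both variables. Wherever $\zeta\neq0$, define
\[
\Psi(p,z)=B(p,\zeta(p,z)).
\]
Then $\Psi(p,0)=0$ and
\begin{equation}\label{scal}
\Psi(tp,t^{1+\mu}z)=t^n\Psi(p,z)\qquad(t>0).
\end{equation}
The quantities $\ell$, $X+Y$ and $X+|z|^{1/(1+\mu)}$ are comparable, as one sees by considering $Y\leq2X$ and $Y\geq2X$ separately.

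By \eqref{scal} it suffices to compute derivatives where $\ell=1$. At such a point, let primes denote derivatives at $t=0$ along the line $(p+t\xi,z+t\eta)$, and put
\[
\omega=\zeta',\qquad \nu^2=|\omega|^2+|\xi|^2/n^2 .
\]

\begin{Lemma}\label{cv}
On the set $\{\ell=1\}$, the derivatives $\Psi_p$, $\Psi_z$, $\Psi_{pz}$ and $\Psi_{zz}$ are bounded, $\Psi_p\cdot z\leq0$, and
\begin{gather}
|\omega-\xi-\eta|\leq\tfrac1{12}|\omega|+|\mu|\,n^{-2}X|w||\xi|,\label{om}\\
\bigl|D^2\Psi[\xi,\eta]-D^2B[\xi,\omega]\bigr|\leq\tfrac12\Lambda\nu^2 .\label{err}
\end{gather}
\end{Lemma}

\begin{proof}
Let $h=\log\ell$. Then
\[
h'=\zeta\cdot\omega+n^{-2}p\cdot\xi,\qquad |h'|\leq\nu,\qquad h''=\zeta\cdot\zeta''+\nu^2-2h'^2 .
\]
Differentiating $z=e^{\mu h}w$ once and twice, we get
\begin{equation}\label{diff}
\omega=\xi+\eta-\mu h'w,\qquad
\zeta''=-2\mu h'(\omega-\xi)-(\mu h''+\mu^2h'^2)\,w .
\end{equation}
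The first identity and \eqref{small} give \eqref{om}. The second gives
\[
(1+\mu\,\zeta\cdot w)\,\zeta\cdot\zeta''=-2\mu h'\,\zeta\cdot(\omega-\xi)-\mu\,(\zeta\cdot w)\bigl(\nu^2-(2-\mu)h'^2\bigr).
\]
As $|\omega-\xi|\leq(n+1)\nu$, it follows that
\[
|\zeta\cdot\zeta''|\leq\frac{12}{11}\Bigl(2|\mu|(n+1)+\frac{1+|\mu|}{12}\Bigr)\nu^2
\leq\frac{12}{11}\Bigl(\frac4{15}+\frac{31}{360}\Bigr)\nu^2\leq\frac{\nu^2}2 .
\]
This proves \eqref{err}, because $D^2\Psi[\xi,\eta]=D^2B[\xi,\omega]-\Lambda\,\zeta\cdot\zeta''$. The same formulas show that the first and second derivatives of $\zeta$ are bounded on $\{\ell=1\}$. The four derivatives of $\Psi$ in the statement do not involve $B_{pp}$, so they are bounded by Lemma \ref{UW}.

Finally, take $\xi=w$ and $\eta=0$. Then $\omega=(1-\mu h')w$, and \eqref{small} gives $|h'|\leq\frac{12}{11}(Y+n^{-2}X)|w|\leq2|w|$. By \eqref{struct},
\[
\Psi_p\cdot z=(B_p+B_\zeta)\cdot w+\mu h'\Lambda\,\zeta\cdot w\leq-\bigl(\tfrac12-2|\mu|\bigr)\Lambda|w|^2\leq0 .\qedhere
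\]
\end{proof}

\subsection{Convexity in the admissible directions}\label{sec:conv}

From now on we identify $(p,z)\in\Rr^d\times\Rr^d$ with $((1,p),(0,z))\in E\times E$. Then $X=\jp p$. By \eqref{change}, the first coordinate of $\zeta$ equals $1$, so $Y\geq1$. Thus $\Psi$ restricts to a piecewise $C^2$ function on $\Rr^d\times\Rr^d$, and $\ell$ is comparable to $N$.

\begin{Lemma}\label{conv}
There is $N_0$ such that, outside the compact set $\{|p|\leq R,\ N\leq N_0\}$,
\[
D^2\Psi[\xi,-\lambda\xi]\geq c\bigl(N^{n-2}+\lambda^2N^{n-2-2\mu}\bigr)|\xi|^2
\]
for every $\xi\in\Rr^d$ and every $\lambda$ admissible at $p$.
\end{Lemma}

\begin{proof}
Let $|\xi|=1$ and write $\lambda=\lambda_0X^\mu$. Then $0<\lambda_0\leq C$ for all $p$, and $|\lambda_0-1|\leq\kappa$ if $|p|\geq R$.

\medskip\noindent\emph{Case (a).} Here $\omega=(1-\lambda)\xi$ is bounded. If $|p|\geq R$, then $(n-1)|\omega|\leq(n-1)\kappa<1$. Lemma \ref{UW} gives $D^2U[\xi,\omega]\geq cN^{n-2}$ and $D^2W[\xi,\omega]\geq-CN^{n-2}$. The claim follows once $\epsilon_0$ is fixed small enough.

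If $|p|\leq R$ and $N$ is large, then $\rho\leq C/N$ is small. By \eqref{hU} and \eqref{hW},
\[
D^2B[\xi,\omega]\geq Y^{n-2}\bigl(\tfrac12\epsilon_0\rho^{-1/2}-C\bigr)\geq cN^{n-2}.
\]

\medskip\noindent\emph{Case (b).} We prove that
\begin{equation}\label{goal}
D^2\Psi[\xi,-\lambda\xi]\geq c\,\ell^{n-2}(\ell/X)^{1/2}.
\end{equation}
This suffices, since $1+\lambda^2\ell^{-2\mu}\leq C(\ell/X)^{1/2}$. We use \eqref{scal} to rescale to $\ell=1$. The relation $\lambda=\lambda_0X^\mu$ is preserved, and so is $\rho$. The conditions on $|p|$ and $N$ below refer to the point before rescaling. Let $\delta=1/(10n)\leq1/30$. By \eqref{om},
\begin{equation}\label{om2}
|\omega|\leq\tfrac{12}{11}\bigl(|\lambda-1|+\delta n^{-2}X|w|\bigr).
\end{equation}
If $|p|\geq R$, we also have
\begin{equation}\label{lam}
|\lambda-1|\leq(1+\delta)\max(X,X^{-1})^\delta-1 .
\end{equation}

Suppose first that $|p|\geq R$ and $Y\leq X$. Then $1/n\leq X\leq n$ and $X|w|\leq2n^2$. Bernoulli's inequality gives $n^\delta\leq1+2\delta(\sqrt n-1)$, so $|\lambda-1|\leq3\delta\sqrt n-2\delta$. Hence $|\omega|\leq1/(3\sqrt n)$ and $\nu^2\leq1/6$. By \eqref{hout} and \eqref{err},
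\[
D^2\Psi[\xi,-\lambda\xi]\geq X^{n-2}-\bigl(\tfrac19+\tfrac1{12}\bigr)Y^{n-2}\geq\tfrac12X^{n-2},
\]
which gives \eqref{goal}.

Suppose next that $X\leq Y$. Then $9/10\leq Y^2\leq1$ and $X|w|\leq2$. Set
\[
\tau=\rho^{-1/4}\geq1,\qquad\beta=n|\omega| .
\]
We claim that
\begin{equation}\label{beta}
\beta\leq\frac\tau2-\frac7{20}.
\end{equation}
If $|p|\geq R$, we use $X^{-\delta}\leq1+4\delta(X^{-1/4}-1)$ and $X^{-1/4}\leq1.014\,\tau$ in \eqref{lam}. This gives
\[
n|\lambda-1|\leq0.1+0.414\,(1.014\,\tau-1)\leq0.42\,\tau-0.31 .
\]
By \eqref{om2}, $\beta\leq\frac{12}{11}(0.42\,\tau-0.31+\frac1{45})\leq0.46\,\tau-0.31$, and \eqref{beta} follows because $\tau\geq1$. If $|p|\leq R$ and $N$ is large, then automatically $X\leq Y$, and $\tau\geq cN^{1/4}$ is large. In this case \eqref{om2} gives $\beta\leq C\rho^{-\delta}\leq C\tau^{2/15}$, so \eqref{beta} holds again.

Since $\Lambda_W\leq\frac23nY^{n-2}$, the error in \eqref{err} is at most $Y^{n-2}(\beta^2+1)/(3n)$. As $n\geq3$, inequality \eqref{hW} yields
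\[
Y^{2-n}D^2\Psi[\xi,-\lambda\xi]\geq\frac{\tau^2}2-\frac{2\beta}{\tau^2}-\frac{7\beta^2+1}{9}.
\]
For $\tau\geq1$, \eqref{beta} implies $\beta\leq\frac3{20}\tau^4$ and $7\beta^2+1\leq\frac74\tau^2$. The right-hand side is therefore at least
\[
\Bigl(\frac12-\frac3{10}-\frac7{36}\Bigr)\tau^2=\frac{\rho^{-1/2}}{180}.
\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bellman}]
For constants $\epsilon,L>0$ let
\[
\Phi(p,z)=\Psi(p,z)-L\,p\cdot z-\epsilon|z|^q .
\]
Since $q>2$, this function is piecewise $C^2$, and $\Phi(p,0)=0$. Property (B1) follows from Lemma \ref{cv}, the scaling \eqref{scal}, and $n\geq2+\mu$. Property (B2) holds because $\Phi_p\cdot z=\Psi_p\cdot z-L|z|^2$.

Taking $\xi=0$ in \eqref{om} and \eqref{err}, and using \eqref{struct}, we find $-\Psi_{zz}\geq cY^{n-2}\ell^{-2\mu}I$. Thus
\[
-\Phi_{zz}\geq\bigl(cY^{n-2}\ell^{-2\mu}+\epsilon|z|^{q-2}\bigr)I .
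\]
If $Y\geq X/2$, then $Y\geq c\ell$. Otherwise $|z|\geq\ell^\mu X/2\geq c\ell^{1+\mu}$. In both cases (B3) follows.

The term $-L\,p\cdot z$ adds $2L\lambda|\xi|^2>0$ to $D^2\Phi[\xi,-\lambda\xi]$. On the compact set excluded in Lemma \ref{conv}, $D^2\Psi$ is bounded and the admissible $\lambda$ lie in a compact subset of $(0,\infty)$. So for $L$ large, $\Psi-L\,p\cdot z$ satisfies (B4) everywhere. The last term of $\Phi$ subtracts at most $C\epsilon\lambda^2N^{n-2-2\mu}|\xi|^2$. Hence (B4) holds for $\epsilon$ small.
\end{proof}

\section{The second-order estimate}\label{sec:second}

We prove Theorem \ref{second} in three steps. All error terms will be bounded by a multiple of
\[
\Rc=N^{n-1+|\mu|}|Dp|+N^{n-1-\mu}|Dy|+N^{n+1+\mu}.
\]
Since $N\geq1$ and $2|\mu|\leq1+\mu$, for every $\epsilon>0$ we have
\begin{equation}\label{rem}
\Rc\leq\epsilon\,\Ee+C_\epsilon N^{n+1+\mu}.
\end{equation}
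We write $A=D^2_{pp}H(x,Du)$. Note that $|A|\leq CN^{\mu_+}$ and $|b|+|y|\leq CN^{1+\mu}$.

\paragraph{Step 1. The differential inequality.}
The Fokker--Planck equation reads $m_t=\div(m(b+y))$, that is,
\begin{equation}\label{logm}
\partial_t\log m=\div(b+y)+(b+y)\cdot y .
\end{equation}
Differentiate this identity and the Hamilton--Jacobi equation with respect to $x_k$. Since $Dp$ and $Dy$ are symmetric,
\begin{align}
m\bigl(\partial_tp_k-(b+y)\cdot Dp_k\bigr)&=-\div(mDp_k)+mH_{x_k}-m^2g'(m)\,y_k,\label{eqp}\\
m\bigl(\partial_ty_k-(b+y)\cdot Dy_k\bigr)&=\div\bigl(m\,(Dy_k+A\,Dp_k+D_pH_{x_k})\bigr).\label{eqy}
\end{align}
Let $F(x,p,y)=\Phi(p,2y/a(x))$. For any $C^1$ function $f$ on $Q$ we have $\frac d{dt}\int mf=\int m(f_t-(b+y)\cdot Df)$. Apply this to $F$ evaluated along the solution, use \eqref{eqp} and \eqref{eqy}, and integrate by parts:
\begin{equation}\label{ident}
\begin{aligned}
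\frac d{dt}\int mF={}&\sum_k\int m\Bigl[D(F_{p_k})\cdot Dp_k-D(F_{y_k})\cdot\bigl(Dy_k+A\,Dp_k+D_pH_{x_k}\bigr)\Bigr]\\
&+\int m\bigl[F_p\cdot D_xH-(b+y)\cdot F_x\bigr]-\int m^2g'(m)\,F_p\cdot y .
\end{aligned}
\end{equation}
The coupling appears only in the last term. By (B2) and $g'\geq0$, its contribution is non-negative, and we discard it.

Next we collect the terms that are quadratic in $(Dp,Dy)$. At a given point, let $e_1,\dots,e_d$ be an orthonormal basis with $Ae_i=a\lambda_ie_i$. Each $\lambda_i$ is admissible. Put $\xi_i=\partial_{e_i}p$ and $\eta_i=(2/a)\,\partial_{e_i}y$. The quadratic terms are
\begin{align*}
&\sum_i\Bigl[(\Phi_{pp}\xi_i+\Phi_{pz}\eta_i)\cdot\xi_i-(\Phi_{zp}\xi_i+\Phi_{zz}\eta_i)\cdot(\eta_i+2\lambda_i\xi_i)\Bigr]\\
&\qquad=\sum_i\Bigl[D^2\Phi[\xi_i,-\lambda_i\xi_i]-\Phi_{zz}(\eta_i+\lambda_i\xi_i)\cdot(\eta_i+\lambda_i\xi_i)\Bigr].
\end{align*}
Here $\Phi_{pz}\eta_i\cdot\xi_i$ has cancelled against $\Phi_{zp}\xi_i\cdot\eta_i$, because the two equations run in opposite directions of time. By (B3) and (B4), the sum is at least $c\,\Ee$.

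For the remaining terms, (B1) gives
\[
|F_x|\leq CN^n,\qquad|F_{px}|\leq CN^{n-1},\qquad|F_{yx}|\leq CN^{n-1-\mu}.
\]
By A\ref{aH} and \eqref{growth}, these terms are therefore bounded by a constant times
\begin{align*}
&N^{n-1}|Dp|+N^{n-1-\mu}\bigl(|Dy|+N^{\mu_+}|Dp|+N^{1+\mu}\bigr)\\
&\qquad+\bigl(N^{n-2-\mu}|Dp|+N^{n-2-2\mu}|Dy|\bigr)N^{1+\mu}+N^{n+1+\mu}\leq C\Rc .
\end{align*}
Integrating \eqref{ident} in time, we obtain
\begin{equation}\label{step1}
c\,\Dd\leq\int mF\,\Big|_{t=T}-\int mF\,\Big|_{t=0}+C\iint m\Rc .
\end{equation}

\paragraph{Step 2. The terms at $t=T$ and $t=0$.}
At $t=T$, $p=Du_T$ is bounded. By (B3), $-\Phi_{zz}\geq cI$, so
\[
\Phi(p,z)\leq\Phi_z(p,0)\cdot z-\tfrac c2|z|^2\leq C .
\]
Thus the first term on the right of \eqref{step1} is at most $C$.

At $t=0$, $z=2D\log m_0/a$ is bounded. By (B1) and $\Phi(p,0)=0$, we have $|F|\leq C\phi(p)$, where $\phi(p)=\jp p^{n-1-\mu}$. This function is convex by \eqref{exps}. Fix a smooth $\chi\geq0$, supported in $I_0$ and equal to $1$ on $[\min m_0,\max m_0]$. By \eqref{eqp},
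\[
\partial_tp_k=-\Delta p_k+b\cdot Dp_k+H_{x_k}-mg'(m)y_k .
\]
Integrating the Laplacian by parts and using the convexity of $\phi$, we get
\begin{align*}
\frac d{dt}\int\chi(m)\phi(p)\geq{}&\int m\chi'(m)\Bigl[\phi\,\partial_t\log m+\sum_k\phi_{p_k}\,y\cdot Dp_k\Bigr]\\
&+\sum_k\int\chi(m)\,\phi_{p_k}\bigl(b\cdot Dp_k+H_{x_k}-mg'(m)y_k\bigr).
\end{align*}
The integrands vanish unless $m\in I_0$. There $m$ is comparable to $1$ and $g'(m)$ is bounded by a universal constant. Moreover, by \eqref{logm},
\[
|\partial_t\log m|\leq C\bigl(|Dy|+N^{\mu_+}|Dp|+N^{2+2\mu}\bigr).
\]
Since $\phi\leq N^{n-1-\mu}$ and $|\phi_p|\leq CN^{n-2-\mu}$, the time derivative above is at least $-C\int m\Rc$. Integrate over $[0,T]$, and recall that $\chi(m_0)=1$ and that $p$ is bounded at $t=T$. This gives
\[
-\int mF\,\Big|_{t=0}\leq C\int\phi(p)\,\Big|_{t=0}\leq C+C\iint m\Rc .
\]

\paragraph{Step 3. Absorption.}
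By Steps 1 and 2 and \eqref{rem},
\[
\Dd\leq C+C\iint mN^{n+1+\mu}\leq C+C\iint m\jp p^{n+1+\mu}+C\iint m|y|^{q+1}.
\]
By Young's inequality and Lemma \ref{fisher}, the last term is at most $\frac12\Dd+C$. Since the solution is smooth, $\Dd$ is finite, and Theorem \ref{second} follows. \qed

\section{Bounds for the Fokker--Planck equation}\label{sec:fp}

\begin{proof}[Proof of Theorem \ref{apriori}]
We first bound $\mathcal I=\iint m\jp p^s$. Theorem \ref{second} and \eqref{exps} give
\begin{equation}\label{DI}
\Dd\leq C+C\mathcal I .
\end{equation}
Write $\jp p^s=\jp p^{s-2}+\jp p^{s-2}p\cdot Dv$ and integrate by parts:
\[
\mathcal I\leq\iint m\jp p^{s-2}+C\iint m\,v\,\bigl(|y|\jp p^{s-1}+\jp p^{s-2}|Dp|\bigr).
\]
Define $r_1$ and $r_2$ by
\[
\frac1{r_1}=\frac1s-\frac1{q+2},\qquad\frac1{r_2}=\frac{n+2-s}{2s}.
\]
Both are positive and finite by \eqref{exps}. Let $r=\max(r_1,r_2)>2$. Since $v\geq1$, Young's inequality with three factors gives
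\begin{align*}
v\,|y|\jp p^{s-1}&\leq\epsilon|y|^{q+2}+\epsilon\jp p^s+C_\epsilon v^r,\\
v\,\jp p^{s-2}|Dp|&\leq\epsilon\jp p^{n-2}|Dp|^2+\epsilon\jp p^s+C_\epsilon v^r .
\end{align*}
By Lemma \ref{fisher} and \eqref{DI}, the terms multiplied by $\epsilon$ contribute at most $C\epsilon(1+\mathcal I)$. We fix $\epsilon$ small and apply Lemma \ref{moments}:
\begin{equation}\label{Ibound}
\mathcal I\leq C+C\iint m\Bigl(\jp p^{s-2}+\jp p^{2+(r-2)\mu_-}\Bigr).
\end{equation}
Both exponents on the right are smaller than $s$. This is clear if $\mu\geq0$. If $\mu<0$, we are in case (b) and $q\geq n$. Then $r\leq2s(n+2)$, and
\[
2+(r-2)\mu_-\leq2+\frac{s(n+2)}{5n}\leq2+\frac s3<s,
\]
because $n\geq3$ and $s\geq9/2$. Young's inequality in \eqref{Ibound} now gives $\mathcal I\leq C$. By \eqref{growth}, $\iint m|b|^\sigma\leq C$.

The passage from this estimate to a bound on $m$ is known (see \cite{BKRS}), and we recall the short argument. Since $\sigma>d+2$, the spatial gradient of the heat kernel belongs to $L^{\sigma/(\sigma-1)}(Q)$. Duhamel's formula for $m_t-\Delta m=\div(mb)$ gives
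\[
\|m\|_{L^\infty(Q)}\leq\max m_0+C\|mb\|_{L^\sigma(Q)}\leq C+C\|m\|_{L^\infty(Q)}^{1-1/\sigma}.
\]
Hence $\|m\|_{L^\infty(Q)}+\|mb\|_{L^\sigma(Q)}\leq C$. Finally, $m=e^{t\Delta}m_0+\div f$, where $f_t-\Delta f=mb$ and $f(\cdot,0)=0$. The $W^{2,1}_\sigma$ estimate and the parabolic Sobolev embedding \cite{LSU} bound $Df$ in $C^{\theta,\theta/2}(Q)$ for any fixed $0<\theta<1-(d+2)/\sigma$.
\end{proof}

Because the estimate does not involve $g$ above $M$, it also applies to couplings that blow up at a finite density.

\begin{Corollary}
Suppose that A\ref{aH}--A\ref{arange} and A\ref{adata} hold, and let $\bar m>\max m_0$. Let $g$ be smooth, non-negative and non-decreasing on $(0,\bar m)$. Assume that $g(m)\geq c(\bar m-m)^{-\alpha}-C$, with $c>0$ and $\alpha\geq(d+2)/\theta$. Then \eqref{mfg}--\eqref{data} has a smooth solution with $0<m<\bar m$.
\end{Corollary}

\begin{proof}
Take $M\in(\max m_0,\bar m)$. Choose couplings $g_k$ satisfying A\ref{ag}, with $g_k=g$ where $g\leq k$ and $g_k\geq k$ elsewhere. Let $(u_k,m_k)$ be the solutions given by Theorem \ref{main}. For large $k$ the universal constants do not depend on $k$. So a subsequence of $m_k$ converges uniformly to some $m\in C^{\theta,\theta/2}(Q)$. Lemma \ref{moments} with $r=2$ and the bound on $\mathcal I$ give $\iint g_k(m_k)\leq C$. By Fatou's lemma, $\iint(\bar m-m)_+^{-\alpha}<\infty$. As $\alpha\theta\geq d+2$, this forces $\max m<\bar m$. Hence $g_k(m_k)=g(m_k)$ for large $k$ in the subsequence.
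\end{proof}

\section{Bounded couplings and the adjoint method}\label{sec:hj}

It remains to prove Lemma \ref{bounded}. It reduces to a Lipschitz estimate for a Hamilton--Jacobi equation with a bounded source. Estimates of this type are known \cite{GPS,CGlip}. For completeness we give a short proof, based like theirs on the adjoint method of Evans \cite{Ev}.

\begin{proof}[Proof of Lemma \ref{bounded}]
Let $\mathcal X=C([0,T];C^1(\Tt^d))$. Given $\bar u\in\mathcal X$, let $m$ solve the Fokker--Planck equation with the bounded field $D_pH(x,D\bar u)$ and initial value $m_0$. By the linear theory \cite{Aro,LSU}, $m$ is positive and H\"older continuous, and it depends continuously on $\bar u$ in the uniform norm. Let $\mathcal T\bar u$ be the solution of
\[
-u_t-\Delta u=g(m)-H(x,D\bar u),\qquad u(\cdot,T)=u_T .
\]
The $W^{2,1}_r$ estimates for the heat equation, with $r>d+2$, show that $\mathcal T:\mathcal X\to\mathcal X$ is continuous and compact. If $u=\vartheta\,\mathcal Tu$ with $\vartheta\in(0,1]$, then $Du$ and $m$ are H\"older continuous and $\min m>0$. Applying the Schauder estimates to the two equations in turn, we see that $u$ and $m$ are smooth. By Schaefer's fixed point theorem, it suffices to bound all such $u$ in $\mathcal X$. In the rest of the proof, constants may depend on $\sup g$ but not on $\vartheta$.

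We have
\begin{equation}\label{hj}
-u_t-\Delta u+\vartheta H(x,Du)=\vartheta g(m),\qquad u(\cdot,T)=\vartheta u_T,
\end{equation}
so $|u|\leq C$ by comparison. Let $K=\max_Q|Du|$, and assume $K>1+\max|Du_T|$. Then $K=\xi\cdot Du(x_0,t_0)$ for some unit vector $\xi$ and some $t_0<T$. Regarding \eqref{hj} as a heat equation with a source bounded by $CK^3$, we get $\|Du(\cdot,t_0)\|_{C^{1/2}}\leq CK^3$. Hence $\xi\cdot Du(\cdot,t_0)\geq K/2$ on a ball of radius $cK^{-4}$.

Let $\varrho$ solve $\varrho_t-\Delta\varrho=\vartheta\div(D_pH\varrho)$ on $[t_0,T]$. As initial value we take a smooth probability density, supported in that ball and bounded by $CK^{4d}$. The double integrals below are over $\Tt^d\times[t_0,T]$. Testing \eqref{hj} with $\varrho$ and using \eqref{growth}, we obtain
\[
\vartheta\iint\jp{Du}^{2+\mu}\varrho\leq C .
\]
Testing the equation for $\varrho$ with $\log\varrho$, we obtain
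\[
\iint\frac{|D\varrho|^2}{\varrho}\leq2\int\varrho\log\varrho\,\Big|_{t=t_0}+\vartheta^2\iint|D_pH|^2\varrho\leq C\log K+CK^{|\mu|}\leq CK .
\]
Finally, differentiate \eqref{hj} in the direction $\xi$, test with $\varrho$, and move the derivative from $g(m)$ to $\varrho$:
\[
\frac K2\leq\max|Du_T|+\vartheta\iint|D_xH|\varrho+\sup g\iint|D\varrho|\leq C+CK^{1/2}.
\]
Therefore $K\leq C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aro}
D.~G. Aronson.
\newblock Non-negative solutions of linear parabolic equations.
\newblock {\em Ann. Scuola Norm. Sup. Pisa (3)}, 22:607--694, 1968.

\bibitem{BKRS}
V.~I. Bogachev, N.~V. Krylov, M.~R\"ockner, and S.~V. Shaposhnikov.
\newblock {\em Fokker--Planck--Kolmogorov Equations}.
\newblock American Mathematical Society, 2015.

\bibitem{Bur}
D.~L. Burkholder.
\newblock Boundary value problems and sharp inequalities for martingale transforms.
\newblock {\em Ann. Probab.}, 12(3):647--702, 1984.

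\bibitem{Bur2}
D.~L. Burkholder.
\newblock Explorations in martingale theory and its applications.
\newblock In {\em \'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}, Lecture Notes in Math. 1464, pages 1--66. Springer, 1991.

\bibitem{CD}
A.~Carbonaro and O.~Dragi\v{c}evi\'c.
\newblock Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients.
\newblock {\em J. Eur. Math. Soc.}, 22:3175--3221, 2020.

\bibitem{CGPT}
P.~Cardaliaguet, P.~J. Graber, A.~Porretta, and D.~Tonon.
\newblock Second order mean field games with degenerate diffusion and local coupling.
\newblock {\em NoDEA Nonlinear Differential Equations Appl.}, 22:1287--1317, 2015.

\bibitem{CLLP}
P.~Cardaliaguet, J.-M. Lasry, P.-L. Lions, and A.~Porretta.
\newblock Long time average of mean field games.
\newblock {\em Netw. Heterog. Media}, 7(2):279--301, 2012.

\bibitem{Cir}
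M.~Cirant.
\newblock On the improvement of H\"older seminorms in superquadratic Hamilton--Jacobi equations.
\newblock {\em J. Funct. Anal.}, 2025. arXiv:2208.00082.

\bibitem{CGlip}
M.~Cirant and A.~Goffi.
\newblock Lipschitz regularity for viscous Hamilton--Jacobi equations with $L^p$ terms.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 37:757--784, 2020.

\bibitem{CG}
M.~Cirant and A.~Goffi.
\newblock Maximal $L^q$-regularity for parabolic Hamilton--Jacobi equations and applications to mean field games.
\newblock {\em Ann. PDE}, 7, 2021. arXiv:2007.14873.

\bibitem{Ev}
L.~C. Evans.
\newblock Adjoint and compensated compactness methods for Hamilton--Jacobi PDE.
\newblock {\em Arch. Ration. Mech. Anal.}, 197(3):1053--1088, 2010.

\bibitem{Gof}
A.~Goffi.
\newblock Quantitative maximal $L^2$-regularity for viscous Hamilton--Jacobi PDEs in 2D and mean field games.
\newblock arXiv:2603.09515, 2026.

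\bibitem{GPSsub}
D.~A. Gomes, E.~Pimentel, and H.~S\'anchez-Morgado.
\newblock Time-dependent mean-field games in the subquadratic case.
\newblock {\em Comm. Partial Differential Equations}, 40(1):40--76, 2015.

\bibitem{GPS}
D.~A. Gomes, E.~Pimentel, and H.~S\'anchez-Morgado.
\newblock Time-dependent mean-field games in the superquadratic case.
\newblock {\em ESAIM Control Optim. Calc. Var.}, 22(2):562--580, 2016.

\bibitem{HMC}
M.~Huang, R.~P. Malham\'e, and P.~E. Caines.
\newblock Large population stochastic dynamic games: closed-loop McKean--Vlasov systems and the Nash certainty equivalence principle.
\newblock {\em Commun. Inf. Syst.}, 6(3):221--251, 2006.

\bibitem{KZ}
F.~Kong and X.~Zeng.
\newblock Maximal regularity and existence for superquadratic parabolic Hamilton--Jacobi equations: the endpoint case.
\newblock arXiv:2609.33798, 2026.

\bibitem{LSU}
O.~A. Ladyzhenskaya, V.~A. Solonnikov, and N.~N. Ural'tseva.
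\newblock {\em Linear and Quasilinear Equations of Parabolic Type}.
\newblock American Mathematical Society, 1968.

\bibitem{LL}
J.-M. Lasry and P.-L. Lions.
\newblock Mean field games.
\newblock {\em Jpn. J. Math.}, 2(1):229--260, 2007.

\bibitem{NT}
F.~Nazarov and S.~Treil.
\newblock The hunt for a Bellman function: applications to estimates for singular integral operators and to other classical problems of harmonic analysis.
\newblock {\em St. Petersburg Math. J.}, 8(5):721--824, 1997.

\bibitem{PV}
S.~Petermichl and A.~Volberg.
\newblock Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular.
\newblock {\em Duke Math. J.}, 112(2):281--305, 2002.

\bibitem{Por}
A.~Porretta.
\newblock Weak solutions to Fokker--Planck equations and mean field games.
\newblock {\em Arch. Ration. Mech. Anal.}, 216(1):1--62, 2015.

\bibitem{VN}
A.~Volberg and F.~Nazarov.
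\newblock Heat extension of the Beurling operator and estimates for its norm.
\newblock {\em St. Petersburg Math. J.}, 15(4):563--573, 2004.

\end{thebibliography}

\end{document}
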